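# Sums of eight cubes of primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently large even integer is a sum of eight cubes of primes, and that almost all integers satisfying the necessary congruence conditions are sums of four cubes of primes. The previous records, nine and five cubes respectively, were set by Hua in 1938. The number four is best possible. The main new ingredient is a minor arc estimate for an eighth moment of cubic exponential sums with arbitrary bounded coefficients.

## 1. Introduction

The Waring–Goldbach problem asks for the least number $H(k)$ of $k$th powers of primes needed to represent all large integers satisfying the natural congruence condition. In 1938 Hua [7] proved that every large odd integer is a sum of nine cubes of primes, so that $H(3)\le 9$. He also proved that almost all admissible integers are sums of five cubes of primes. His bound $H(k)\le 2^k+1$ has since been improved for every $k\ge4$, but not for $k=3$; see [13].

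The following approximations to an eight-cubes theorem were known.

* Roth [18] showed that every large integer is a sum of seven cubes of primes and one positive cube. Brüdern [2] and Kawada [9] restricted the last variable to almost-primes. For even integers, Kawada and Zhao [10] restricted it to a product of two primes.
* Zhao [21] showed that all but $O(N^{1/6+\varepsilon})$ even integers up to $N$ are sums of eight cubes of primes.
* Liu and Liu [14] showed that every large even integer is a sum of eight cubes of primes and a bounded number of powers of $2$.
* Ren [17] showed that the sums of four cubes of primes have positive lower density. After work of Z. Liu [15], Elsholtz and Schlage-Puchta [5] obtained the lower bound $0.009664$. The conjectured density is $25/126=0.198\ldots$.

The recent linear bound in Waring's problem due to Chow and Dietmann [3] uses variables with many prime factors, and does not address these questions.

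**Theorem 1.** *Every sufficiently large even integer is a sum of eight cubes of primes. That is, $H(3)\le 8$.*

Let
$$\mathcal N=\{n\in\mathbb N:\ 2\mid n,\quad n\not\equiv\pm1,\pm3 \pmod 9,\quad n\not\equiv\pm1\pmod 7\}.$$

**Theorem 2.** *For every $A>0$, all but $O_A(N(\log N)^{-A})$ of the integers $n\le N$ in $\mathcal N$ are sums of four cubes of primes. In particular, the set of sums of four cubes of primes has natural density $25/126$.*

Four cannot be reduced, since only $O(N(\log N)^{-3})$ integers up to $N$ are sums of at most three cubes of primes.

**Corollary.** *Every sufficiently large odd integer is the sum of a prime and four cubes of primes.*

These results rest on an estimate in which primes play no part. For large $P$ put
$$P_1=P,\quad P_2=P^{5/6},\quad P_3=P^{25/36},\quad P_4=P^{125/216},\qquad V=P_1P_2P_3P_4 .$$
Thus $P_{j+1}=P_j^{5/6}$.

**Theorem 3.** *For $1\le j\le4$ let $g_j(\alpha)=\sum_{P_j\le x<2P_j}a_j(x)e(\alpha x^3)$, where $|a_j(x)|\le1$. Then, uniformly for $0<\eta\le1$,*
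$$\int_{\{\alpha\in[0,1):\ |g_2(\alpha)|\le\eta P_2\}}|g_1g_2g_3g_4|^2\,d\alpha\ \ll_\varepsilon\ V^2P^{-3+\varepsilon}\big(P^{-1/250}+\eta^{2/9}\big).$$

Here $V^2P^{-3}$ is the expected size of the major arc contribution. Classical eighth moment estimates reach this size up to a factor $P^\varepsilon$, and a ninth variable is then used to make the minor arcs negligible. Theorem 3 makes the ninth variable unnecessary.

### The method

In this outline we ignore factors $P^\varepsilon$. Cut $[0,1)$ into intervals $I$ of length about $P_2^{-3}$, on which $g_2,g_3,g_4$ are essentially constant. Consider the *local mass* $P\int_I|g_1|^2$.

By Gallagher's lemma, the local mass is controlled by the mean square of the short sums
$$\frac1y\sum_{x<n\le x+y}a_1(n)e(\alpha n^3),\qquad x\asymp P,\quad y\asymp x^{1/2}.$$
Such sums over primes were estimated by Huang [8] for $y\ge x^{3/4+\varepsilon}$, and by Matomäki, Shao, Tao and Teräväinen [16] for $y\ge x^{5/8+\varepsilon}$. At length $x^{1/2}$ we do not attempt a pointwise bound. We only count the intervals $I$ on which the local mass is large.

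Weyl differencing shows that at most $R=\lambda^{-4}$ intervals have local mass about $\lambda$. The other three sums give $R$ intervals a total normalised weight of at most $R^{1/4}$. The product $\lambda R^{1/4}$ equals $1$, so these bounds save nothing. We improve each of them in part of the range.

1. If $\lambda$ is somewhat larger than $P^{-1/4}$, a duality argument gives $R\ll\lambda^{-3}$.
2. By passing to the longer intervals that contain the given ones, we replace $R^{1/4}$ by $R^{1/8}P_3^{1/6}$ in the critical range. This gives a saving when $\lambda<P_3^{-1/3}$.

The two ranges overlap because $P_3<P^{3/4}$.

Diminishing ranges go back to Hardy and Littlewood and to Davenport [4], and the ratio $5/6$ is Vaughan's [19]. The duality argument is that of Halász–Montgomery and Tomas–Stein, in the arithmetic form given by Bourgain [1]. Zhao [21] used a related device in the Waring–Goldbach problem. The new steps are to apply it to local masses (Proposition 5) and to combine it with an estimate across several scales (Lemma 6).

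## 2. Notation and quoted results

We write $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\mathbb Z$. The letter $p$ denotes a prime, $\tau$ is the divisor function, and $\sum^*$ is a sum over reduced residues. Statements involving $\varepsilon$ hold for every small fixed $\varepsilon>0$, and its value may change from line to line. The parameters $P$ and $X$ are large. Put
$$S(q,a,b)=\sum_{x \bmod q}e\big((ax^3+bx)/q\big).$$

Besides the Siegel–Walfisz and Cauchy–Davenport theorems, we use the following results.

**(A)** (Hua's lemma [20, Lemma 2.5].) If $k(\alpha)=\sum_{Y\le y<2Y}e(\alpha y^3)$, then $\int_0^1|k|^4\ll Y^{2+\varepsilon}$ and $\int_0^1|k|^8\ll Y^{5+\varepsilon}$.

**(B)** ([20, Lemma 4.1 and Theorem 4.2].) If $(a,q)=1$, then $S(q,a,b)\ll q^{1/2+\varepsilon}(q,b)$ and $S(q,a,0)\ll q^{2/3}$.

**(C)** (Gallagher [6, Lemma 1].) For a finitely supported sequence $d(n)$, and $U=1/(2\Delta)$,
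$$\int_{-\Delta}^{\Delta}\Big|\sum_n d(n)e(n\beta)\Big|^2d\beta\ll U^{-2}\int_{\mathbb R}\Big|\sum_{u<n\le u+U}d(n)\Big|^2du .$$

**(D)** (Kumchev [12, Theorems 2 and 3].) There is an absolute constant $C_0$ such that, if $q\le X^{12/7}$, $(a,q)=1$ and $|q\alpha-a|<X^{-12/7}$, then
$$\sum_{X\le p<2X}e(\alpha p^3)\ll X^{13/14+\varepsilon}+\frac{q^\varepsilon X(\log X)^{C_0}}{(q+X^3|q\alpha-a|)^{1/2}} .$$

**(E)** (A special case of Koukoulopoulos [11, Theorem 1.2].) Let $h=X^{1/4}$ and
$$E(y;q)=\max_{(b,q)=1}\Big|\sum_{\substack{y<p\le y+h\\ p\equiv b\ (\mathrm{mod}\ q)}}\log p-\frac h{\varphi(q)}\Big| .$$
For fixed $A,B>0$ and $q\le(\log X)^B$, one has $\int_X^{2X}E(y;q)\,dy\ll hX(\log X)^{-A}$.

Only (A) and (B) are needed for Theorem 3.

For $Y\ge1$, let $\mathcal D(Y)$ be the partition of $[0,1)$ into half-open intervals of length $2^{-\nu}$, where $Y\le 2^\nu<2Y$. These partitions are nested. For a smooth function $G$ on an interval $I$ we have
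$$\sup_I|G|^2\le\frac2{|I|}\int_I|G|^2+2|I|\int_I|G'|^2. \tag{2.1}$$
If $G$ is a trigonometric polynomial whose frequencies are $O(Y)$, then (2.1) and Parseval's identity give
$$\sum_{I\in\mathcal D(Y)}\sup_I|G|^2\ll Y\int_0^1|G|^2. \tag{2.2}$$

## 3. A differenced cubic Weyl sum

**Lemma 1.** *If $(a,q)=1$, then $|S(q,a,b)|^2\ll q^{1+\varepsilon}(q,b)$.*

*Proof.* Bounds of this type are classical, but we include the argument. For coprime $q_1,q_2$ we have $S(q_1q_2,a,b)=S(q_1,aq_2^2,b)S(q_2,aq_1^2,b)$. It therefore suffices to show that
$$|S(p^k,a,b)|\le C_\varepsilon\, p^{k(1/2+\varepsilon)}(p^k,b)^{1/2}.$$
This follows from (B) if $p\nmid b$, and it is trivial if $p\mid b$ and $k=1$. So suppose that $p\mid b$ and $k\ge2$.

If $p\ne3$, the substitution $x\mapsto x+p^{k-1}z$ shows that the terms with $p\nmid x$ cancel. Hence $|S(p^k,a,b)|\le p^{k-1}$, which suffices for $k\le3$. For $k\ge4$, write $x=py$ and shift $y$ by $p^{k-3}$. This shows that the sum vanishes unless $p^2\mid b$. In that case it equals $p^2S(p^{k-3},a,b/p^2)$, and the bound follows by induction on $k$.

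If $p=3$, put $l=\lfloor k/2\rfloor$. The substitution $x\mapsto x+3^{k-l}z$ shows that only those $x$ with $3^l\mid 3ax^2+b$ contribute. They lie in $O((3^l,b)^{1/2})$ classes modulo $3^l$. Hence $S(3^k,a,b)\ll3^{k/2}(3^k,b)^{1/2}$. ∎

In this section and the next, put
$$H=X^{1/2},\qquad M=HX^2=X^{5/2},\qquad \psi(x,h)=(x+h)^3-x^3 .$$
Fix smooth functions $w_1,w_2:\mathbb R\to[0,1]$. We take $w_1$ supported in $[1/2,3]$ and equal to $1$ on $[1,2]$, and $w_2$ supported in $[-6,6]$ and equal to $1$ on $[-5,5]$. Define
$$\Phi(\gamma)=\frac1{HX}\sum_{x,h\in\mathbb Z}w_1\Big(\frac xX\Big)w_2\Big(\frac hH\Big)e(\gamma\psi(x,h))$$
and
$$\Omega(\gamma)=\sum_{q\le X^{3/4}}\frac1q\sum_{a=1}^q\big(1+M\|\gamma-a/q\|\big)^{-2}.$$

**Lemma 2.** *For all real $\gamma$ we have $\Phi(\gamma)\ll X^{-1/2+\varepsilon}+\Omega(\gamma)^{2/3}$.*

*Proof.* Let $Z=X^{1-\varepsilon}$. By Dirichlet's theorem, $\gamma=a/q+\beta$ with $(a,q)=1$, $q\le M/Z$ and $|\beta|\le Z/(qM)$.

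*Case 1: $q>Z$.* The terms with $h=0$ contribute $O(1/H)$. For the others we apply Cauchy's inequality in $h$ and expand the square. Since $\psi(x+d,h)-\psi(x,h)$ is linear in $x$ with slope $6hd$, we get
$$|\Phi(\gamma)|^2\ll\frac1X+\frac1M\sum_{0<|h|\le6H}\ \sum_{|d|\le3X}\min\big(X,\|6hd\gamma\|^{-1}\big)\ll\frac1X+\frac{X^\varepsilon}M\sum_{1\le n\le108HX}\min\big(X,\|n\gamma\|^{-1}\big).$$
As $|\beta|\le q^{-2}$, the last sum is $O((HX/q+1)(X+q\log 2q))$. Therefore
$$|\Phi(\gamma)|^2\ll X^{2\varepsilon}\Big(\frac1q+\frac1X+\frac qM\Big)\ll X^{-1+3\varepsilon}.$$

*Case 2: $q\le Z$.* For each $h$, apply Poisson summation to $x$ in residue classes modulo $q$. After the substitution $x=Xt$, the integral with frequency $c\ne0$ has phase
$$\phi(t)=\beta\psi(Xt,h)-cXt/q.$$
Since $|\beta|M\le X^{1-\varepsilon}/q$, we have $|\phi'|\asymp|c|X/q\ge|c|X^\varepsilon$. Also $\phi''\ll|\phi'|$ and $\phi'''=0$. Repeated integration by parts shows that the frequencies $c\neq0$ contribute $O(1/X)$ to $\Phi(\gamma)$.

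In the integral with $c=0$, replace $x$ by $x-h/2$, and note that $\psi(x-h/2,h)=3hx^2+h^3/4$. This gives
$$\Phi(\gamma)=\frac1{HX}\int_{X/3}^{4X}\sum_{h}G(h)\,w_x(h)\,e(3\beta x^2h)\,dx+O(1/X),$$
where
$$G(h)=\frac1q\sum_{y\bmod q}e\Big(\frac{a\psi(y,h)}q\Big),\qquad w_x(h)=w_1\Big(\frac{x-h/2}X\Big)w_2\Big(\frac hH\Big)e\Big(\frac{\beta h^3}4\Big).$$
Since $|\beta|H^3\le1$, we have $w_x^{(j)}(h)\ll_j H^{-j}$. Moreover
$$\frac1q\sum_{h\bmod q}G(h)e(bh/q)=q^{-2}|S(q,a,b)|^2.$$
Poisson summation in $h$ now yields
$$\Phi(\gamma)\ll\frac1X+\sum_{b\in\mathbb Z}\frac{|S(q,a,b)|^2}{q^2}\,\vartheta(b),\qquad \vartheta(b)=\frac1X\int_{X/3}^{4X}\frac{dx}{(1+H|3\beta x^2-b/q|)^2}.$$

Put $D=1+M|\beta|$ and $b_0=qD/H$. Clearly $\vartheta(0)\ll D^{-2}$. For every $b$ we have $\vartheta(b)\ll 1/D$. This is trivial if $M|\beta|\le1$, and otherwise follows from the substitution $u=3H\beta x^2$. If $|b|\ge100b_0$, then $|3\beta x^2|\le|b|/(2q)$, so that $\vartheta(b)\ll (q/(Hb))^2$. Thus
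$$\vartheta(b)\ll D^{-1}\min(1,b_0^2/b^2)\qquad(b\neq0).$$

We have $\sum_{n\ge1}\min(1,y^2/n^2)\ll y$ for all $y>0$. Hence
$$\sum_{b\ne0}(q,b)\min(1,b_0^2/b^2)\ll\sum_{d\mid q}d\cdot\frac{b_0}d=\tau(q)b_0 .$$
By Lemma 1, the terms with $b\ne0$ therefore contribute $O(q^{-1+\varepsilon}b_0/D)=O(X^\varepsilon/H)$.

By (B), the term $b=0$ contributes $O(q^{-2/3}D^{-2})$. This is $O(\Omega(\gamma)^{2/3})$ if $q\le X^{3/4}$, and $O(X^{-1/2})$ otherwise. ∎

**Lemma 3.** (i) *We have $\int_0^1\Omega^{4/3}\ll X^{-2+\varepsilon}$.*

(ii) *If $\mathcal R$ is a set of $R\le X^{7/4}$ left endpoints of intervals in $\mathcal D(M)$, then*
$$\sum_{\alpha,\alpha'\in\mathcal R}\Omega(\alpha-\alpha')\ll X^\varepsilon R.$$

*Proof.* By Poisson summation,
$$(1+M\|\theta\|)^{-2}\le\sum_{k\in\mathbb Z}\frac1{1+M^2(\theta+k)^2}=\frac\pi M\sum_{n\in\mathbb Z}e^{-2\pi|n|/M}e(n\theta).$$
Write $\tau^*(n)=\#\{q\le X^{3/4}:q\mid n\}$. Summing over $a$ and $q$ gives
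$$\Omega(\gamma)\le\frac\pi M\sum_{n\in\mathbb Z}\tau^*(n)e^{-2\pi|n|/M}e(n\gamma). \tag{3.1}$$
Here $\tau^*(0)\le X^{3/4}$, and $\tau^*(n)\ll|n|^\varepsilon$ for $n\ne0$. It follows that $\int\Omega\ll X^{3/4}/M$ and, by Parseval's identity, that $\int\Omega^2\ll X^\varepsilon/M$. Part (i) follows from $\int\Omega^{4/3}\le(\int\Omega)^{2/3}(\int\Omega^2)^{1/3}$.

By (3.1), the sum in (ii) is at most
$$\frac\pi M\sum_n\tau^*(n)e^{-2\pi|n|/M}\Big|\sum_{\alpha\in\mathcal R}e(n\alpha)\Big|^2 .$$
The term $n=0$ is $O(R^2X^{-7/4})=O(R)$. The elements of $\mathcal R$ are distinct multiples of $2^{-\nu}$, where $2^\nu\asymp M$. So the sum of $|\sum_\alpha e(n\alpha)|^2$ over any $2^\nu$ consecutive integers $n$ is $2^\nu R$. The terms $n\ne0$ therefore contribute $O(X^\varepsilon R)$. ∎

We also need Vaughan's sixth moment estimate [19], which follows quickly from these lemmas.

**Lemma 4** (Vaughan). *Let $Y=X^{5/6}$. The equation*
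$$x_1^3-x_2^3=y_1^3+y_2^3-y_3^3-y_4^3$$
*has $O(X^{1+\varepsilon}Y^2)$ integer solutions with $X\le x_i<2X$ and $Y\le y_i<2Y$.*

*Proof.* Since $Y^3=M$, every solution has $|x_1-x_2|\le14M/(3X^2)<5H$. With $k$ as in (A), the number of solutions is therefore at most $HX\int_0^1\Phi\,|k|^4$. By Lemmas 2 and 3(i) and (A), this is
$$\ll X^{1+\varepsilon}\int|k|^4+HX\Big(\int\Omega^{4/3}\Big)^{1/2}\Big(\int|k|^8\Big)^{1/2}\ll X^{\varepsilon}\big(XY^2+X^{1/2}Y^{5/2}\big).$$
The first term dominates. ∎

## 4. Large values of the local mass

Let $g(\alpha)=\sum_{X\le x<2X}a(x)e(\alpha x^3)$ with $|a(x)|\le1$. For $J\in\mathcal D(M)$ define
$$m_g(J)=X^{-2}\sum_{\substack{I\in\mathcal D(X^3)\\ I\subset J}}\sup_I|g|^2 .$$
Note that
$$X\int_J|g|^2\le m_g(J). \tag{4.1}$$

**Proposition 5.** *Let $R(\lambda)$ be the number of $J\in\mathcal D(M)$ with $m_g(J)>\lambda$. There is an absolute constant $C_1$ such that:*

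(a) *$m_g(J)\ll1$ for every $J$;*

(b) *$R(\lambda)\ll X^\varepsilon\lambda^{-4}$ for $\lambda\ge C_1X^{-1/2}$;*

(c) *$R(\lambda)\ll X^\varepsilon\lambda^{-3}$ for $\lambda\ge X^{-6/25}$.*

*Proof.* The function $\tilde g=g'/(16\pi iX^3)$ has the same form as $g$, and (2.1) gives
$$m_g(J)\ll X\int_J|g|^2+X\int_J|\tilde g|^2.$$
Let $\alpha_J$ be the left endpoint of $J$. Then
$$\begin{aligned}\int_J|g|^2&\ll\int_{\mathbb R}|g(\alpha_J+\beta)|^2\Big(\frac{\sin(\pi M\beta/2)}{\pi M\beta/2}\Big)^2d\beta\\&=\frac2M\sum_{x,y}a(y)\overline{a(x)}\max\Big(0,1-\frac{2|y^3-x^3|}M\Big)e\big(\alpha_J(y^3-x^3)\big).\end{aligned}$$
Only terms with $|y-x|\le H$ occur, and $X/M=1/(HX)$. The same calculation applies to $\tilde g$. Hence $m_g(J)\ll|T_1(\alpha_J)|+|T_2(\alpha_J)|$, where $T_1$ and $T_2$ are independent of $J$ and have the form
$$T(\alpha)=\frac1{HX}\sum_{|h|\le H}\ \sum_{X\le x<2X}c(x,h)e(\alpha\psi(x,h)),\qquad|c(x,h)|\le1 .$$
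This proves (a).

For (b) and (c), it suffices to bound the cardinality $R$ of a set $\mathcal R$ of endpoints $\alpha_J$ at which one such $T$ satisfies $|T(\alpha_J)|\gg\lambda$.

(b) Separate the terms with $h=0$, and apply Cauchy's inequality to the rest. This gives
$$|T(\alpha)|^2\ll\frac1X+\frac1M\sum_{0<|h|\le H}\Big|\sum_xc(x,h)e(\alpha\psi(x,h))\Big|^2\ll\frac1X+\frac{|K(\alpha)|}M,$$
where $K$ collects the off-diagonal terms of the squares. We have
$$\psi(x,h)-\psi(y,h)=3h(x-y)(x+y+h).$$
So the divisor bound gives $K(\alpha)=\sum_{0<|n|\le15M}\kappa(n)e(n\alpha)$ with $\kappa(n)\ll X^\varepsilon$.

If $C_1$ is large enough, then $|K(\alpha)|\gg M\lambda^2$ on $\mathcal R$. Now (2.2) gives $RM^2\lambda^4\ll M^2X^\varepsilon$, as required.

(c) Choose numbers $z_\alpha$ of modulus $1$ with $z_\alpha T(\alpha)=|T(\alpha)|$. Then
$$R\lambda\ll\frac1{HX}\sum_{|h|\le H}\ \sum_{X\le x<2X}\Big|\sum_{\alpha\in\mathcal R}z_\alpha e(\alpha\psi(x,h))\Big| .$$
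Apply Cauchy's inequality, insert the majorant $w_1(x/X)w_2(h/H)$, and expand the square. By Lemma 2,
$$R^2\lambda^2\ll\sum_{\alpha,\alpha'\in\mathcal R}|\Phi(\alpha-\alpha')|\ll R^2X^{-49/100}+\sum_{\alpha,\alpha'\in\mathcal R}\Omega(\alpha-\alpha')^{2/3}.$$
The first term on the right can be absorbed on the left, since $\lambda^2\ge X^{-48/100}$.

The proof of (b) shows that $R\le X^{7/4}$, so Lemma 3(ii) applies. By Hölder's inequality,
$$R^2\lambda^2\ll(R^2)^{1/3}(X^\varepsilon R)^{2/3}.$$
Hence $R\ll X^\varepsilon\lambda^{-3}$. ∎

By (a), (b) and a dyadic decomposition, every family $\mathcal E\subset\mathcal D(M)$ satisfies
$$\sum_{J\in\mathcal E}m_g(J)^4\ll X^\varepsilon+|\mathcal E|X^{-2}. \tag{4.2}$$

## 5. Proof of Theorem 3

Put $u_j=|g_j|/P_j$, so that $u_j\ll1$, and put $\mathcal D_j=\mathcal D(P_j^3)$. For $j\le3$ we have $P_{j+1}^3=P_j^{5/2}$. So Section 4 applies, with $X=P_j$, to
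$$m_j(J)=\sum_{I\in\mathcal D_j,\ I\subset J}\sup_Iu_j^2\qquad(J\in\mathcal D_{j+1}).$$

Apply (2.2) to $g_j^4$ and to $g_3g_4^2$. The coefficients $a_j$ are bounded by $1$, so the resulting integrals are at most the corresponding numbers of solutions. By (A) and Lemma 4,
$$\sum_{J\in\mathcal D_j}\sup_Ju_j^8\ll P^\varepsilon \tag{5.1}$$
and
$$\sum_{J\in\mathcal D_3}\sup_J(u_3^2u_4^4)\ll P_3^{2+\varepsilon}P_4^{-2}=P_3^{1/3+\varepsilon}. \tag{5.2}$$

For $\mathcal E\subset\mathcal D_2$, put
$$W(\mathcal E)=\sum_{I\in\mathcal E}\sup_I\,(u_2u_3u_4)^2 .$$

**Lemma 6.** *If the intervals of $\mathcal E$ are contained in at most $R$ intervals of $\mathcal D_3$, then*
$$W(\mathcal E)\ll P^\varepsilon\big(1+RP_2^{-2}\big)^{1/4}R^{1/8}\min\big(R^{1/8},P_3^{1/6}\big).$$
*In particular, this holds whenever $|\mathcal E|\le R$.*

*Proof.* Let $\mathcal E'\subset\mathcal D_3$ and $\mathcal E''\subset\mathcal D_4$ consist of the intervals that contain a member of $\mathcal E$. Then $|\mathcal E''|\le|\mathcal E'|\le R$. We first show that
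$$\Theta:=\sum_{J\in\mathcal E'}\sup_J(u_3^2u_4^4)\ll P^\varepsilon\min\big(R^{1/4},P_3^{1/3}\big). \tag{5.3}$$
For $R\ge P_3^{4/3}$ this follows from (5.2). For smaller $R$, group the intervals $J$ according to the member of $\mathcal E''$ containing them. By Hölder's inequality, (4.2) and (5.1),
$$\Theta\le\sum_{K\in\mathcal E''}m_3(K)\sup_Ku_4^4\le R^{1/4}\Big(\sum_{K\in\mathcal E''}m_3(K)^4\Big)^{1/4}\Big(\sum_{K\in\mathcal D_4}\sup_Ku_4^8\Big)^{1/2}\ll P^\varepsilon R^{1/4}.$$
This proves (5.3).

Now group the members of $\mathcal E$ in the same way. Hölder's inequality gives
$$\begin{aligned}W(\mathcal E)&\le\sum_{J\in\mathcal E'}m_2(J)\cdot\sup_Ju_3\cdot\sup_J(u_3u_4^2)\\&\le R^{1/8}\Big(\sum_{J\in\mathcal E'}m_2(J)^4\Big)^{1/4}\Big(\sum_{J\in\mathcal D_3}\sup_Ju_3^8\Big)^{1/8}\Theta^{1/2}.\end{aligned}$$
The lemma follows from (4.2), (5.1) and (5.3). ∎

*Proof of Theorem 3.* By (4.1), the integral in the theorem, divided by $V^2P^{-3}$, is
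$$P^3\int_{u_2\le\eta}(u_1u_2u_3u_4)^2\ll\sum_{I\in\mathcal D_2}m_1(I)\min\Big(\eta^2,\ \sup_I(u_2u_3u_4)^2\Big).$$
Split $\mathcal D_2$ into the family with $m_1(I)\le C_1P^{-1/2}$ and the families
$$\mathcal E_\lambda=\{I:\lambda<m_1(I)\le2\lambda\},\qquad\lambda=2^iC_1P^{-1/2}\quad(i\ge0).$$
By Proposition 5(a), only $O(\log P)$ of these are nonempty.

*The family with $m_1(I)\le C_1P^{-1/2}$.* Apply Lemma 6 with $R=|\mathcal D_3|\ll P^{25/12}$. The contribution is
$$\ll P^{-\frac12+\frac5{48}+\frac{25}{96}+\frac{25}{216}+\varepsilon}=P^{-17/864+\varepsilon}.$$

*The range $C_1P^{-1/2}\le\lambda\le P^{-6/25}$.* By Proposition 5(b), we may apply Lemma 6 with $R\ll P^\varepsilon\lambda^{-4}$. The contribution of $\mathcal E_\lambda$ is
$$\begin{aligned}\ll P^\varepsilon\lambda\big(1+\lambda^{-1}P_2^{-1/2}\big)\lambda^{-1/2}P_3^{1/6}&\ll P^{-\frac3{25}+\frac{25}{216}+\varepsilon}+P^{\frac14-\frac5{12}+\frac{25}{216}+\varepsilon}\\&=P^{-23/5400+\varepsilon}+P^{-11/216+\varepsilon}.\end{aligned}$$

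*The range $\lambda>P^{-6/25}$.* By Proposition 5(c), we have $|\mathcal E_\lambda|\ll P^\varepsilon\lambda^{-3}\le P_2^2$. Lemma 6 then gives $W(\mathcal E_\lambda)\ll P^\varepsilon\lambda^{-3/4}$. The contribution of $\mathcal E_\lambda$ is therefore
$$\ll P^\varepsilon\min\big(\lambda^{-2}\eta^2,\lambda^{1/4}\big)\le P^\varepsilon(\lambda^{-2}\eta^2)^{1/9}(\lambda^{1/4})^{8/9}=P^\varepsilon\eta^{2/9}.$$

Each of $17/864$, $23/5400$ and $11/216$ exceeds $1/250$, so the theorem follows. ∎

## 6. The circle method

Put $L=\log P$ and
$$f_1(\alpha)=\sum_{P\le p<2P}(\log p)e(\alpha p^3),\qquad f_j(\alpha)=\sum_{P_j\le p<2P_j}e(\alpha p^3)\quad(j=2,3,4).$$
Write
$$F(\alpha)=f_1(\alpha)f_2(\alpha)f_3(\alpha)f_4(\alpha)=\sum_nr(n)e(n\alpha).$$
If $r(n)>0$, then $n$ is a sum of four cubes of primes. Let $\Pi=f_2(0)f_3(0)f_4(0)$, so that $\Pi\asymp VP^{-1}L^{-3}$.

Put $\omega(n)=\frac13n^{-2/3}$ for $P^3\le n<8P^3$, and $\omega(n)=0$ otherwise. Partial summation gives
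$$v(\beta):=\sum_n\omega(n)e(n\beta)\ll P(1+P^3\|\beta\|)^{-1}. \tag{6.1}$$
Finally, define
$$s(q,a)=\frac1{\varphi(q)}\sum_{x\bmod q}^*e\Big(\frac{ax^3}q\Big),\qquad \mathcal A_n(q)=\sum_{a\bmod q}^*s(q,a)^4e\Big(-\frac{an}q\Big),\qquad\mathfrak S(n,Q)=\sum_{q\le Q}\mathcal A_n(q).$$

**Proposition 7.** *Fix $A>0$, and then fix $B$ sufficiently large in terms of $A$. With $Q=L^B$ we have*
$$\sum_n\big|r(n)-\Pi\,\mathfrak S(n,Q)\,\omega(n)\big|^2\ll V^2P^{-3}L^{-A}.$$

*Proof.* By Parseval's identity, the left side equals $\int_0^1|F-F^*|^2$, where
$$F^*(\alpha)=\Pi\sum_{q\le Q}\ \sum_{a\bmod q}^*s(q,a)^4v(\alpha-a/q).$$
Let $\delta=1/100$ and $\Delta=P^\delta P_2^{-3}=P^{\delta-5/2}$. For reduced fractions $a/q$ modulo $1$ with $q\le P^\delta$, the arcs
$$\mathfrak M(q,a)=\{\alpha:\|\alpha-a/q\|\le\Delta\}$$
are disjoint. Let $F^\flat(\alpha)=\Pi s(q,a)^4v(\alpha-a/q)$ on the arcs with $q\le Q$, and let $F^\flat=0$ elsewhere.

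By (6.1) we have $\int_{\|\beta\|>\Delta}|v|^2\ll P^{-3/2}$. Hence $\int|F^*-F^\flat|^2\ll Q^4V^2P^{-7/2}$. It remains to bound $\int|F-F^\flat|^2$, which we do in three regions.

*The minor arcs.* Suppose that $\alpha$ lies in none of the arcs $\mathfrak M(q,a)$. By Dirichlet's theorem, choose $a$ and $q$ satisfying the hypotheses of (D) with $X=P_2$. Then $q+P_2^3|q\alpha-a|>P^\delta$, so (D) gives $|f_2(\alpha)|\le P^{-\delta/3}P_2$.

Apply Theorem 3 with $\eta=P^{-\delta/3}$, $g_1=f_1/\log(2P)$, and $g_j=f_j$ for $j\ge2$. It shows that these $\alpha$ contribute $O(V^2P^{-3-c})$ for an absolute constant $c>0$.

*The arcs with $Q<q\le P^\delta$.* Write $\alpha=a/q+\beta$ with $|\beta|\le\Delta$. Then (D) applies to each of $f_2,f_3,f_4$ with these $a$ and $q$. Its second term dominates, because $q+P_j^3q|\beta|\le2P^{2\delta}$ while $P_4^{1/14}>P^{4\delta}$. Hence
$$|f_2f_3f_4|^2\ll(V/P)^2L^{6C_0}q^{-3+\varepsilon}(1+P_2^3|\beta|)^{-1}.$$

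By (4.1) and Proposition 5(a), the integral of $|f_1|^2$ over any interval of length $P_2^{-3}$ is $O(L^2/P)$. Cut each arc into such intervals. The total contribution of these arcs is then
$$\ll V^2P^{-3}L^{6C_0+3}\sum_{q>Q}q^{-2+\varepsilon}\ll V^2P^{-3}L^{6C_0+3}Q^{-1/2}.$$
This is acceptable when $B$ is large.

*The arcs with $q\le Q$.* Write $s=s(q,a)$. We claim that, for every fixed $A'$,
$$\int_{-\Delta}^\Delta|f_1(a/q+\beta)-s\,v(\beta)|^2d\beta\ll P^{-1}L^{-A'}. \tag{6.2}$$

Let $U=1/(2\Delta)$ and $J_u=\{t\in[P,2P):u<t^3\le u+U\}$. This is an interval of length $O(U/P^2)$. By (C), the left side of (6.2) is $O(U^{-2}\int_0^{8P^3}|\Xi(u)|^2du)$, where
$$\Xi(u)=\sum_{p\in J_u}(\log p)e(ap^3/q)-s\sum_{u<n\le u+U}\omega(n).$$
The last sum is $|J_u|+O(P^{-2})$. Trivially $\Xi(u)\ll LU/P^2$.

Let $h=P^{1/4}$. For every interval $J\subset[P,2P)$ and every residue $b$,
$$\sum_{\substack{p\in J\\ p\equiv b\ (\mathrm{mod}\ q)}}\log p=\frac1h\int_J\ \sum_{\substack{y<p\le y+h\\ p\equiv b\ (\mathrm{mod}\ q)}}\log p\ dy+O(hL).$$
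Indeed, both sides give the same weight to each prime at distance more than $h$ from the endpoints of $J$. Splitting $\Xi(u)$ into residue classes, we obtain
$$\Xi(u)\ll \frac qh\int_{J_u}E(y;q)\,dy+qhL .$$

Each $y$ belongs to $J_u$ for a set of $u$ of measure at most $U$. So (E) gives, for every fixed $A''$,
$$\int_0^{8P^3}|\Xi(u)|\,du\ll qUPL^{-A''}+qP^{13/4}L\ll QUPL^{-A''}.$$
Multiplying by the trivial bound for $\Xi$, and taking $A''=A'+B+1$, proves (6.2).

For $j=2,3,4$, the Siegel–Walfisz theorem gives
$$f_j(a/q+\beta)=sf_j(0)+O\big(P_jL^{-A'}+P_jP_2^3|\beta|\big).$$
By (6.1) we have $|v(\beta)|P_2^3|\beta|\ll P^{1/2}$. Thus, on $\mathfrak M(q,a)$,
$$F-F^\flat\ll(V/P)\big(|f_1(a/q+\beta)-s\,v(\beta)|+L^{-A'}|v(\beta)|+P^{1/2}\big).$$
Now use (6.2), together with $\int_0^1|v|^2\ll P^{-1}$ and $\Delta P=P^{\delta-3/2}$. Each arc contributes $O(V^2P^{-3}L^{-A'})$. There are at most $Q^2$ arcs, so the choice $A'=A+2B$ completes the proof. ∎

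## 7. Proofs of Theorems 1 and 2

**Lemma 8.** *For $n\ge1$, the series $\mathfrak S(n)=\sum_{q\ge1}\mathcal A_n(q)$ converges absolutely, and*
$$\sum_{n\le N}|\mathfrak S(n)-\mathfrak S(n,Q)|\ll NQ^{-1/3}.$$
*For $n\in\mathcal N$ we have $\mathfrak S(n)\gg1/\log n$.*

*Proof.* The function $\mathcal A_n(q)$ is multiplicative in $q$. Put $\gamma_3=2$, and $\gamma_p=1$ for $p\ne3$. If $k>\gamma_p$ and $p\nmid a$, the substitution $x\mapsto x+p^{k-\gamma_p}z$ shows that $s(p^k,a)=0$.

For $p\nmid a$, the standard bound for Gauss sums gives $s(p,a)\ll p^{-1/2}$. Also $s(p,a)$ depends only on the coset of $a$ modulo cubes. Hence $s(p,a)^4$ is a linear combination of at most three characters $\chi(a)$, with coefficients $O(p^{-2})$. Using Gauss sums again, we get
$$\mathcal A_n(p)\ll p^{-3/2}(p,n)^{1/2}. \tag{7.1}$$
Therefore $\mathcal A_n(q)\ll q^{-3/2+\varepsilon}(q,n)^{1/2}$. Since $\sum_{n\le N}(q,n)\le N\tau(q)$, the first two assertions follow.

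By orthogonality, the Euler factor of $\mathfrak S(n)$ at $p$ is $p^{\gamma_p}\varphi(p^{\gamma_p})^{-4}$ times the number of solutions in units of
$$x_1^3+x_2^3+x_3^3+x_4^3\equiv n\pmod{p^{\gamma_p}}.$$
For $p=2,3,7$, this congruence is soluble precisely under the conditions defining $\mathcal N$. For odd $p\equiv2\pmod3$ every unit is a cube, so it is soluble. For $p\equiv1\pmod3$ with $p\ge13$ it is soluble by the Cauchy–Davenport theorem, because $4(p-1)/3-3\ge p$.

Thus, for $n\in\mathcal N$, each Euler factor is bounded below by a positive number depending only on $p$. Using (7.1) for large $p$, we obtain $\mathfrak S(n)\gg(\varphi(n)/n)^{C}$ for an absolute constant $C$. This is $\gg1/\log n$. ∎

*Proof of Theorem 2.* Consider the integers $n\in\mathcal N\cap[P^3,8P^3)$ with $r(n)=0$. By Lemma 8, each has $\mathfrak S(n)\ge2c/L$ for an absolute constant $c>0$. By the same lemma, $|\mathfrak S(n,Q)|\ge c/L$ for all but $O(P^3LQ^{-1/3})$ of them.

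Each remaining $n$ contributes
$$\gg(\Pi P^{-2}L^{-1})^2\gg V^2P^{-6}L^{-8}$$
to the sum in Proposition 7. So there are $O(P^3L^{8-A})$ such $n$. Here $A$ is arbitrary, and $B$ may be taken as large as we please. Covering $[N^{1/2},N]$ by intervals of the form $[P^3,8P^3)$ proves the first assertion.

The set $\mathcal N$ has density $\frac12\cdot\frac59\cdot\frac57=\frac{25}{126}$. A sum of four cubes of primes lies in $\mathcal N$ unless one of the primes is $2$, $3$ or $7$. There are only $O(N(\log N)^{-3})$ sums of the latter kind up to $N$. This proves the second assertion. ∎

*Proof of Theorem 1.* Let $n$ be large and even. The set $\mathcal N$ occupies five classes modulo $9$ and five classes modulo $7$. By the pigeonhole principle and the Chinese remainder theorem, there is a class modulo $126$ all of whose members $m\in(0,n)$ satisfy $m\in\mathcal N$ and $n-m\in\mathcal N$.

There are $n/126+O(1)$ such $m$. By Theorem 2, for all but $o(n)$ of them, both $m$ and $n-m$ are sums of four cubes of primes. ∎

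*Proof of the Corollary.* Let $n$ be large and odd. There are six reduced classes modulo each of $9$ and $7$. As before, there is therefore a reduced class modulo $126$ whose primes $p<n$ all satisfy $n-p\in\mathcal N$. There are $\gg n/\log n$ such primes. By Theorem 2 with $A=2$, some $n-p$ is a sum of four cubes of primes. ∎

The thresholds in these results are ineffective, because Section 6 relies on Siegel's theorem.
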